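\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\head}[1]{\medbreak\noindent{\bf #1}}
\newcommand{\qed}{\nobreak\hfill$\square$}

\begin{document}
\title{Hearing the shape of a surface with spectral boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
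\maketitle

\begin{abstract}
Let $P$ be the Dirac operator on a compact negatively curved surface whose boundary is a closed
geodesic. We show that, with spectral boundary conditions, the heat trace of $P^*P$ distinguishes any
two generic smooth metrics that are not isometric. The proof rests on a wave trace formula in which a ray
that meets the boundary orthogonally may continue from any other boundary point.\\
Subject Code: Primary 58J53; Secondary 58J32, 58J47, 53C24.
\end{abstract}

Let $M$ be a compact connected oriented surface with a smooth Riemannian metric and a spin structure.
We call $M$ {\it admissible} if its Gauss curvature $K$ is negative and $\partial M$ is a single closed
geodesic. Let
$$P:C^\infty(S^+)\rightarrow C^\infty(S^-)$$
be the Dirac operator. We subject $P$ to the spectral boundary condition $\cB$ of Atiyah, Patodi, and
Singer \cite{APS} and put $D_\cB:=(P_\cB)^*P_\cB$. In the notation of Gilkey and Kirsten \cite{GK}, this is
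the case $m=2$, $\psi=0$, $\Theta=0$. The structures are not product near $\partial M$.

In any dimension $m$, the heat trace $\Tr\{e^{-tD_\cB}\}$ has a complete expansion whose first $m$
coefficients are local \cite{GS,Gr}. Dowker, Gilkey, and Kirsten \cite{DGK} computed $a_0$, $a_1$, and
$a_2$, and Gilkey and Kirsten \cite{GK} computed $a_3$. Each of these formulas reads one geometric integral
off the spectrum, and so gives a partial answer to the question of Kac \cite{Kac}. In this paper we show that
for generic admissible surfaces the heat trace determines the whole geometry.

For comparison, we recall the closest uniqueness theorems in the literature on the Laplacian. Some concern
finite dimensional families, such as generic hyperbolic surfaces \cite{Wo} and nearly circular ellipses
\cite{HZ}. Others require analyticity and a symmetry \cite{Ze}. Those for smooth metrics of variable negative
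curvature concern deformations \cite{GuKa} or nearby metrics \cite{Sh,DDMO,Hu}. Otal \cite{Ot} and Croke
\cite{Cr} proved that a negatively curved closed surface is determined by the lengths of its closed geodesics
when each length is marked by its homotopy class. However, the trace formulas of \cite{DG,GM} give the
lengths without the marking. For hyperbolic surfaces with boundary, the unmarked lengths of orthogonal arcs are
studied in \cite{MM,LQ}. We shall see that the non-local character of $\cB$ supplies the marking.

A {\it trajectory} is a unit speed geodesic which is reflected at $\partial M$ by the usual law. A {\it chord}
$c$ is a trajectory which leaves $\partial M$ orthogonally and stops when it next meets $\partial M$
orthogonally. It may be reflected obliquely in between. Its end points are its {\it feet}, and $\ell_c$ is its
length. A {\it prime} is either a chord, or a primitive closed trajectory which never meets $\partial M$
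orthogonally; the boundary itself is a closed prime. We do not distinguish a prime from its reverse. An
admissible surface is {\it generic} if the lengths of its primes form a linearly independent family over
$\mathbb Q$. Our main result is:

\begin{theorem}\label{T1}\ \begin{enumerate}
\item On a given surface, the generic metrics form a dense $G_\delta$ subset of the admissible metrics in the
$C^\infty$ topology.
\item If two generic surfaces $M_1$ and $M_2$ have the same heat trace $\Tr\{e^{-tD_\cB}\}$, then there is an
isometry $M_1\rightarrow M_2$ which preserves the spin structures.
\end{enumerate}\end{theorem}

The two surfaces are not assumed to be analytic, symmetric, close to each other, or even homeomorphic. Both
are assumed to be generic; we do not compare a generic surface with an arbitrary one. Some hypothesis is needed,
because the construction of Sunada \cite{Su} applies to $\cB$. Indeed, map $\pi_1(M)$ onto
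$SL_3({\mathbb F}_2)$ so that $\partial M$ goes to an element of order $7$. The actions on points and on lines give
two isospectral admissible covers of degree $7$. They are not isometric if $M$ has no local isometries.

Let $\lambda_j^2$, with $\lambda_j>0$, be the non-zero eigenvalues of $D_\cB$. We shall use only the
singularities of the wave trace
$$w(t):=\textstyle\sum_je^{-it\lambda_j}.$$
We say that $w$ has {\it amplitude $\cA$ of weight $k$} at $T>0$ if, for every smooth $\rho$ supported
sufficiently near $T$,
\begin{equation}\label{amp}
\int\rho(t)e^{i\lambda t}w(t)\,dt=T\cA\,\rho(T)e^{i\lambda T}\lambda^{-k/2}+O(\lambda^{-k/2-1})
\quad\text{as }\lambda\rightarrow+\infty.
\end{equation}
Let $L$ be the length of $\partial M$, let $s\in{\mathbb R}/L{\mathbb Z}$ be arc length, and put
$[s,s']:=\sin(\pi(s-s')/L)$. We fix a real representative for each foot. Along an oriented chord $c$, let $J_c$ solve
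$J''+KJ=0$ with $J(0)=1$ and $J'(0)=0$. Then $J_c>0$ and $J_c'(\ell_c)>0$.

\begin{theorem}\label{T2} Let $M$ be admissible.\begin{enumerate}
\item The distribution $w$ is smooth near $T>0$ unless $T$ is a multiple of the length of a closed prime or is a
sum of lengths of chords, repetitions being allowed.
\item Let $M$ be generic and let $c$ be a chord with feet $a,b$. Then $w$ has an amplitude $\cA(c)$ of weight $1$ at
$\ell_c$, and
$$|\cA(c)|=\frac{2}{L\,|[a,b]|}\Big(\frac{2\pi}{J_c'(\ell_c)}\Big)^{1/2}.$$
\item Let $c'\ne c$ be a second chord, with feet $a',b'$. Then $w$ has an amplitude $\cA(c,c')\ne0$ of weight $2$ at
$\ell_c+\ell_{c'}$, and
$$1-\frac{2\cA(c)\cA(c')}{\cA(c,c')}=\Delta(c,c'):=
\Big(\frac{[a,a'][b,b']+[a,b'][b,a']}{[a,b][a',b']}\Big)^2.$$
\end{enumerate}\end{theorem}

The times in (2) and (3) are not lengths of closed trajectories. They arise because a singularity which arrives
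along a normal is emitted again from all of $\partial M$. That spectral boundary conditions spread supports along the
boundary is known from the Cauchy problem \cite{DGM,BG}. The effect on the trace resembles diffraction at a cone
point \cite{Wu,Hi,FW}, and we borrow from \cite{Hi,FW} the idea of using cyclicity to keep the computation
away from the singular place. Assertion (3) says that the spectrum measures the relative position of the feet of any two
chords. We prove Theorem \ref{T2} first and then deduce Theorem \ref{T1} (2) from it.

We need some standard geometry. Let $r$ be the distance to $\partial M$. Near $\partial M$ the metric is
$dr^2+\gamma(r,s)^2ds^2$, where $\gamma=1$ and $\partial_r\gamma=0$ at $r=0$. Thus the double $X$ of $M$ has a
$C^2$ metric of negative curvature. Let $\tilde X$ be its universal cover, let $\partial\tilde X$ be the circle at
infinity, and let $\pr:\tilde X\rightarrow M$ be the projection. Trajectories are the projections of geodesics. We have
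$M=\tilde X/G$ for a discrete group $G$ whose orientation preserving subgroup is $G^+=\pi_1(X)$. A non-trivial
element of $G$ fixes exactly two points at infinity.

The components of $\pr^{-1}(\partial M)$ are the {\it walls}. They form a locally finite family, and $G$ permutes them
transitively. The stabilizer of a wall is generated by the reflection in it and a translation by $L$. These
reflections are the only non-trivial elements of finite order. Two distinct walls have no common point, even at
infinity, and they have a unique common perpendicular. The nearest point projection to a wall extends continuously to
the points at infinity other than its two ends; we call the image of such a point its {\it foot} on the wall. A
sequence of walls which leaves every compact set has a subsequence converging to a point at infinity.

\begin{lemma}\label{L3}\ \begin{enumerate}
\item Only finitely many primes have length below a given bound. The two feet of a chord are distinct, and distinct
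chords have no common foot.
\item The pairs of feet of chords are dense in $\partial M\times\partial M$.
\item Theorem \ref{T1} (1) holds.
\end{enumerate}\end{lemma}

\head{Proof.} The finiteness holds because $G$ is discrete and cocompact. A foot determines its chord. If the two feet
of $c$ were equal, then $c$ would coincide with its reverse $\bar c$. It would then meet $\partial M$ orthogonally at its
midpoint, contrary to the definition. This proves (1).

Let $I$ and $I'$ be disjoint open arcs of $\partial M$ and let $W$ be a wall. The pairs of fixed points of elements of
$G^+$ are dense in $\partial\tilde X\times\partial\tilde X$. Choose $g\in G^+$ so that the feet on $W$ of its attracting and
repelling fixed points lie over $I$ and $I'$. For large $n$, the common perpendicular of $W$ and $g^nW$ begins over
$I$. By applying $g^{-n}$, we see that it ends over $I'$. It projects to a path $c\,\bar c\,c\cdots$ with distinct end
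points, so these end points are the feet of $c$. This proves (2).

The primes correspond to the $G$-conjugacy classes of maximal cyclic subgroups of $G^+$. The length of a prime is the
translation length of a generator or half of it, and which case occurs depends only on the group. Hence the lengths form
a fixed countable family of continuous functions on the Baire space of admissible metrics. Suppose that a non-trivial
rational relation holds at some metric. It involves a prime other than $\partial M$. Distinct primes meet in finite
sets, so there is a bump function $\varphi\ge0$ in the interior which is positive somewhere on this prime and vanishes near
the other primes in the relation. Multiply the metric by $e^{\epsilon\varphi}$ with $\epsilon>0$ small. The other lengths do not
change. The chosen length strictly increases, since a closed geodesic of $X$ is the unique shortest curve in its class.
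Thus each relation defines a closed nowhere dense set. This proves (3). \qed
\medbreak

Let $\cD$ be the full Dirac operator on $S^+\oplus S^-$. Near $\partial M$ we use the oriented frame
$(\partial_r,\gamma^{-1}\partial_s)$ and multiply spinors by $\gamma^{1/2}$. Since $\partial M$ is connected, it carries the
bounding spin structure. A spinor is therefore a function $u=u_1e_1+u_2e_2$ which is antiperiodic in $s$, and
\begin{equation}\label{dirac}
\cD=\begin{pmatrix}-i\partial_r&{\sf p}\\ {\sf p}&i\partial_r\end{pmatrix},\qquad
{\sf p}:=-i\gamma^{-1/2}\partial_s\gamma^{-1/2}.
\end{equation}
The chiral bundles are the lines $u_1=\mp iu_2$. The tangential operator is
$(u_1,u_2)\mapsto(\partial_su_2,-\partial_su_1)$, and it has no kernel. The condition that the boundary value lie in its
negative spectral subspace reads
\begin{equation}\label{bc}
u_1=\cH u_2,\qquad \cH:=-i\sgn(-i\partial_s),\qquad \cH(s,s')=\frac1{L\,[s,s']}.
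\end{equation}
The last expression is the kernel of $\cH$ off the diagonal. With this condition $\cD$ is self-adjoint, and the domain of
$|\cD|^n$ lies in the Sobolev space $H^n$ \cite{BB}. Its positive eigenvalues are the $\lambda_j$. Let $\Pi$ be its positive spectral
projection, let $\cE^n$ be the Sobolev scale defined by $\cD$ on the range of $\Pi$, and put
$$U(t):=\Pi e^{-it\cD},\qquad (\cU f)(t):=U(t)f,\qquad\text{so that } w(t)=\Tr\{U(t)\}.$$

A {\it wave} is a tempered distribution $u$ in $t$, with values in the domain of $\cD$, whose {\it source}
$F:=(\partial_t+i\cD)u$ lies in Melrose's class ${\mathcal N}({\mathbb R}\times M)$. Then $u\in{\mathcal N}$ as well, and the boundary
wave front sets $\WF_b$ are defined; see \cite[Section 18.3]{Ho}. Let $\lambda$ and $\xi$ be the frequencies of
$e^{i(\xi s-\lambda t)}$. For $|\xi|<\lambda$ put
$$\xi=\lambda\sin\vartheta,\quad|\vartheta|<\tfrac\pi2,\qquad\text{and let}\quad
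e(\theta):=\cos(\tfrac\theta2)e_1+\sin(\tfrac\theta2)e_2.$$
At $r=0$ the system has two simple characteristic roots. The departing wave is polarized along $e(\vartheta)$ and the
arriving wave along $e(\pi-\vartheta)$.

We use Taylor's decoupling \cite{Ta}. There are classical tangential operators $B_\pm$ of order $0$, which commute with
translations in $t$ and have principal symbol $\tan(\vartheta/2)$ at $r=0$, such that the substitution
\begin{equation}\label{dec}
u_1=v_++B_-v_-,\qquad u_2=B_+v_++v_-
\end{equation}
splits the system into two scalar hyperbolic equations in $r$. This holds for small $r$, microlocally in
$|\xi|<\lambda/4$. The function $v_-$ carries the arriving singularities and $v_+$ carries the departing ones. We cut off the symbols
so that they are supported in $|\xi|\le\lambda/2$, $\lambda\ge\lambda_0$. At $r=0$, Fourier transformation in $t$ turns $B_\pm$
into families $B_\pm(\lambda)$ of operators on $\partial M$. Their $L^2$ norms are at most $\frac12$ if $\lambda_0$ is large. Thus
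(\ref{dec}) defines $v_\pm$, and (\ref{bc}) is exactly the relation
$$v_+=\cR(\lambda)v_-\ \text{ at }r=0,\qquad \cR:=(1-\cH B_+)^{-1}(\cH-B_-).$$
Let $\Psi^n$ denote the pseudodifferential operators of order $n$ and type $(1,0)$ on $\partial M$. Let $S^{-1}$ denote any
symbol of order $-1$ in $\lambda$ which is smooth in the other variables. The next Lemma is an elementary hyperbolic
counterpart of the weakly parametric calculus of \cite{GS}.

\begin{lemma}\label{L4}\ \begin{enumerate}
\item For every $n$, the family $\langle\lambda\rangle^n\partial_\lambda^n\cR(\lambda)$ is bounded in $\Psi^0$.
\item Off the diagonal, the kernel of $\cR(\lambda)$ is $\cH(s,s')+S^{-1}$.
\item If $v_-|_{r=0}$ is microlocally smooth at all points with $t=t_0$, $\xi=0$, $\lambda>0$, then so is $v_+|_{r=0}$.
\end{enumerate}\end{lemma}

\head{Proof.} The symbols of $B_\pm$ have order $0$ jointly in $(\xi,\lambda)$ and are supported in $|\xi|\le\lambda/2$. Hence
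$\lambda^n\partial_\lambda^nB_\pm$ is bounded in $\Psi^0$. The inverses $(1-\cH B_+)^{-1}$ are uniformly bounded on $L^2$, so they
are bounded in $\Psi^0$ by Beals' commutator characterization \cite{Be}. Differentiation gives (1).

The principal symbols of $B_\pm$ vanish at $\xi=0$. Therefore $\lambda^{n+1}\partial_\lambda^nB_\pm$ is bounded in $\Psi^1$. The same
then holds for
$$\cR-\cH=(1-\cH B_+)^{-1}(\cH B_+\cH-B_-).$$
The kernels of a bounded family in $\Psi^1$ are bounded in $C^\infty$ off the diagonal. This proves (2).

Let $\kappa_1$ and $\kappa_2$ be Fourier multipliers of order $0$ which cut off to narrow cones about $\{\xi=0,\lambda>0\}$, with
$\kappa_1=1$ on a conic neighborhood of the support of $\kappa_2$ for large $\lambda$. As $\partial M$ is compact, we may assume that
$\kappa_1v_-$ is smooth for $t$ near $t_0$. By (1), $\cR$ is pseudolocal in $t$. So $\cR\kappa_1v_-$ is a smooth $L^2$ valued function of $t$
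near $t_0$, and $\kappa_2\cR\kappa_1v_-$ is smooth there. Again by (1), the Fourier matrices of $\cR(\lambda)$ and of its derivatives are
$O(\langle\xi-\xi'\rangle^{-\infty})$ uniformly in $\lambda$. So $\kappa_2\cR(1-\kappa_1)$ is smoothing. This proves (3). \qed
\medbreak

Let $\Sigma$ be the unit tangent bundle of $M$, with each vector at the boundary identified with its mirror image. Let
$\Lambda\subset\Sigma$ be the circle of normal vectors. Collapse $\Lambda$ to one point to obtain a compact metrizable space
$\hat\Sigma$, and fix a metric on it. A {\it ray} is a curve which follows the billiard flow, except that on reaching $\Lambda$ it may
{\it jump} to any point of $\Lambda$. Rays are continuous in $\hat\Sigma$. Two visits to $\Lambda$ are separated by the length of a chord,
so the rays on a bounded interval form an equicontinuous family which is closed under uniform limits. A closed ray is
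either a multiple of a closed prime or a cyclic sequence of oriented chords.

The characteristic points with $\lambda=1$ are identified with ${\mathbb R}\times\Sigma$. We write $\WF(u)$ for the image in
${\mathbb R}\times\hat\Sigma$ of this part of $\WF_b(u)$. For $f\in\cE^{-\infty}$, let $\WF(f)\subset\hat\Sigma$ be the slice of $\WF(\cU f)$ at
$t=0$. A {\it cutoff} $Q$ is the sum of a constant and a scalar classical pseudodifferential operator of order $0$ whose kernel is
compactly supported in the interior. Let $Z(Q)\subset\hat\Sigma$ be its microsupport; this includes all boundary points if
the constant is not $0$.

Finally, let $c$ be an oriented chord from $a$ to $b$. Lift $c$ to $\tilde X$. The distance from the initial wall defines a smooth
function $d_c(r,s)$ near the last segment of $c$. On that segment $s=b$, $d_c=\ell_c-r$, and $\partial_sd_c=0$.

\begin{lemma}\label{L5}\ \begin{enumerate}
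\item Let $u$ be a wave with source $F$. Then $\WF(u)\setminus\WF(F)$ is a union of rays, each of which continues in both
directions until it meets $\WF(F)$. If $f\in\cE^{-\infty}$ and $\WF(f)$ is empty, then $f\in\cE^\infty$.
\item Let $Q_1,\dots,Q_n$ be cutoffs, let $0\le t_1\le\dots\le t_n\le T$, and put
$$\cW:=U(T-t_n)Q_nU(t_n-t_{n-1})\cdots Q_1U(t_1).$$
If no closed ray $z$ of period $T$ satisfies $z(t_j)\in Z(Q_j)$ for all $j$, then $\Tr\{U(t-T)\cW\}$ is smooth near $t=T$.
\item The geometric optics solution which leaves $\partial M$ near $a$ as $e^{i\lambda(r-t)}(e_1+S^{-1})$ approaches $b$ as
$e^{i\lambda(d_c-t)}m_c$. On the last segment of $c$ we have
$$m_c=\varepsilon(c)(\gamma/J_c)^{1/2}e_2+S^{-1},\qquad\partial_s^2d_c=J_c'(\ell_c)\,\gamma/J_c,\qquad|\varepsilon(c)|=1.$$
The number $\alpha(c):=\varepsilon(c)e^{i\pi/4}(2\pi/J_c'(\ell_c))^{1/2}$ satisfies $\alpha(\bar c)=-\alpha(c)$.
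\item Let $M$ be generic and let $T$ be the sum of the lengths of $k$ distinct chords. Then $w$ has amplitude
$\sum_z\cA_z$ of weight $k$ at $T$. The sum is over the cyclic sequences $z=(c_1,\dots,c_k)$ of these chords with orientations.
If $c_j$ runs from $a_j$ to $b_j$ and if $b_0:=b_k$, then
$$\cA_z:=\textstyle\prod_{j=1}^k\alpha(c_j)\,\cH(a_j,b_{j-1}).$$
\end{enumerate}\end{lemma}

\head{Remark.} Theorem \ref{T2} follows from this Lemma. Its first assertion is (2) with $n=0$. For $k=1$, the sequences in
(4) are $c$ and $\bar c$. Since $\alpha$ and $\cH$ are both odd under reversal,
\begin{equation}\label{one}\cA(c)=\frac{2\alpha(c)}{L\,[a,b]}.\end{equation}
For $k=2$ there are four sequences. Put $p:=[a,a'][b,b']$ and $q:=[a,b'][b,a']$. Then $p-q=[a,b][a',b']$, and $p$, $q$, $p-q$ are
non-zero by Lemma \ref{L3} (1). We obtain
$$\cA(c,c')=\frac{2\alpha(c)\alpha(c')}{L^2}\Big(\frac1p-\frac1q\Big)\ne0,\qquad
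1-\frac{2\cA(c)\cA(c')}{\cA(c,c')}=1+\frac{4pq}{(p-q)^2}=\Delta(c,c').$$

\head{Proof of (1).} We work outside $\WF_b(F)$. In the interior we apply H\"ormander's propagation theorem to
$\partial_t^2+\cD^2$. At a boundary point with $\xi\ne0$, the operator $\cH$ is microlocally the constant $-i\sgn\xi$.

If $|\xi|>|\lambda|$, the problem is elliptic. Indeed, the decaying solution of the system with frozen coefficients has
$$u_1/u_2=(\lambda+i\sqrt{\xi^2-\lambda^2})/\xi\ne-i\sgn\xi.$$
So $u$ is regular at these points.

Let $0<|\xi|\le\lambda$. Condition (\ref{bc}) says that one chiral component $u'$ has microlocally smooth boundary value. As
$\cD^2$ preserves chirality, $u'$ solves a scalar wave equation with Dirichlet data. The other component is regular wherever
$u'$ is, because its $t$ derivative is $-i\cD u'$ plus a component of $F$. By the theorem of Melrose and Sj\"ostrand
(\cite{MS}; \cite[Theorem 24.5.3]{Ho}), singularities of $u'$ propagate along generalized bicharacteristics. These are just our
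trajectories. In fact, since $\partial M$ is geodesic, we have $|\ddot r|\le Cr$ away from the reflections. By Gronwall's inequality,
$r^2+\dot r^2$ vanishes either identically or never.

Let $\xi=0$, and suppose that $\WF_b(F)$ misses $\{t_0\}\times\Lambda$. If $u$ is regular on every normal trajectory just before
it arrives at time $t_0$, then $v_-$ is regular on $\{t_0\}\times\Lambda$. By Lemma \ref{L4} (3) so is $v_+$, and hence so is $u$.

Thus every singularity can be followed backwards along a ray for a short time. As $\WF(u)$ is closed, we can continue until
we meet $\WF(F)$. For the forward direction we use the symmetry $u(t)\mapsto(-\bar u_2,\bar u_1)(-t)$, which is globally defined,
takes waves to waves, and reverses rays.

The wave $\cU f$ is regular where $\lambda<0$, and by ellipticity also where $\lambda=0$. If $\WF(f)$ is empty, then $\cU f$ is smooth.
This means that $f\in\cE^\infty$. \qed

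\head{Proof of (2).} For a cutoff $Q$, the operator $\Pi Q$ is bounded on every $\cE^n$, and
$$\WF(\Pi Qf)\subset\WF(f)\cap Z(Q).$$
In the interior this inclusion is a statement about the ordinary Cauchy problem. At the boundary it holds because data with compact
support in the interior need a positive time to reach $\partial M$. Hence, by (1), every point of $\WF(\cW f)$ is the end of a ray $z$ on
$[0,T]$ with $z(0)\in\WF(f)$ and $z(t_j)\in Z(Q_j)$. By the hypothesis and by compactness, there is an $\eta>0$ so that
\begin{equation}\label{gap}\dist(z(0),z(T))\ge2\eta\quad\text{for every ray with }z(t_j)\in Z(Q_j)\text{ for all }j.\end{equation}

Choose $\epsilon>0$ so that rays move less than $\eta/10$ in time $2\epsilon$. Let $\psi\in C_c^\infty(-\epsilon,0)$ have integral $1$. Write
multiplication by $\psi(t)$ as a finite sum of operators $\Xi_i$ of order $0$ on ${\mathbb R}\times M$ whose kernels are supported in
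$-\epsilon<t,t'<0$. We take each $\Xi_i$ to be either an interior pseudodifferential operator or a tangential one in a thin collar.
We also arrange that the characteristic part of its microsupport in $\lambda>0$ lies over a set $C_i\subset\hat\Sigma$ of diameter less
than $\eta/10$. Put
$$A_i:=\cU^*\Xi_i\cU,\qquad\text{so that }\textstyle\sum_iA_i=\Pi.$$
Commutators of $A_i$ with $\cD$ correspond to commutators of $\Xi_i$ with $\partial_t$. Hence $A_i$ is bounded on every $\cE^n$.

For $t\ge0$, $\cU A_if$ is the positive frequency part of the wave with source $\Xi_i\cU f$ which vanishes for $t<-\epsilon$. By (1),
$\WF(A_if)$ lies within $\eta/10$ of $C_i$, and it is empty unless $\WF(f)$ comes within $\eta/10$ of $C_i$. Now
$$\Tr\{U(\tau)\cW\}=\textstyle\sum_{i,j}\Tr\{U(\tau)A_j\cW A_i\}=\sum_{i,j}\Tr\{A_iU(\tau)A_j\cW\}.$$
If $\dist(C_i,C_j)<\eta$, then $A_j\cW A_i$ maps $\cE^{-\infty}$ to $\cE^\infty$ by (\ref{gap}). If $\dist(C_i,C_j)\ge\eta$, then
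$\Xi_i\cU U(\tau)A_jf$ is smooth, jointly in $|\tau|<\epsilon$, for every $f\in\cE^{-\infty}$. So $A_iU(\tau)A_jf$ is a smooth function of $\tau$ with
values in $\cE^\infty$. By the closed graph theorem, the operators in both cases are bounded from $\cE^{-n}$ to $\cE^n$ for every $n$,
together with their $\tau$ derivatives. Thus every term of the sum is smooth for $|\tau|<\epsilon$. \qed

\head{Proof of (3).} There are no caustics, because $J_c>0$. Before the multiplication by $\gamma^{1/2}$, the transport equation says that
the leading amplitude is $J_c^{-1/2}$ times a parallel spinor $u$. At an oblique reflection we substitute
$e(\pi-\vartheta)+\varrho(\vartheta)e(\vartheta)$ into $u_1=-i\sgn(\vartheta)u_2$ and find
$$\varrho(\vartheta)=-i\sgn(\vartheta)e^{-i|\vartheta|}.$$
This has modulus $1$. At the end of $c$ the polarization is $e(\pi)=e_2$, and the formula for $m_c$ follows.

The gradient of $d_c+r$ vanishes along $c$. With $J_c$ evaluated at $\ell_c-r$, we therefore have
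$$\partial_s^2d_c=\gamma^2\Big(\frac{J_c'}{J_c}+\frac{\partial_r\gamma}\gamma\Big)
=\frac\gamma{J_c}\,(\gamma J_c'+J_c\,\partial_r\gamma).$$
Since $\gamma(r,b)=J_{\bar c}(r)$, the last factor is the Wronskian of two Jacobi fields along $c$. It is constant, and its values at the two ends are
$J_c'(\ell_c)$ and $J_{\bar c}'(\ell_c)$.

It remains to show that $\varepsilon(\bar c)=-\varepsilon(c)$. Let $\tilde u$ be the spinor which belongs to $\bar c$. The form
$\det(u,\tilde u)=u_1\tilde u_2-u_2\tilde u_1$ is parallel. At a reflection, $u$ changes from $x\,e(\pi-\vartheta)$ to
$x\varrho(\vartheta)e(\vartheta)$, while $\tilde u$, travelling backwards, changes from $y\,e(\pi+\vartheta)$ to $y\varrho(-\vartheta)e(-\vartheta)$. The values of
the determinant on the two sides are $-xy\varrho(-\vartheta)$ and $xy\varrho(\vartheta)$, and these agree. So the determinant is constant along $c$. At
$a$ it is $\det(e_1,\varepsilon(\bar c)e_2)=\varepsilon(\bar c)$. At $b$ it is $\det(\varepsilon(c)e_2,e_1)=-\varepsilon(c)$. \qed

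\head{Proof of (4).} By genericity, the closed rays of period $T$ are exactly the sequences $z$ in the statement, up to translation in time.
By Lemma \ref{L3} (1), each of their jumps joins two different points. They meet $\partial M$ transversally, and finitely often in each period.

Choose $\delta>0$ smaller than the time between any two successive meetings. Then choose $\chi\in C_c^\infty({\rm int}\,M)$ equal to $1$ outside a
collar so thin that none of these rays lies over the support of $1-\chi$ at two times $\delta$ apart. By (2),
$\Tr\{U(t-\delta)(1-\chi)U(\delta)(1-\chi)\}$ is smooth near $T$. Hence, modulo a smooth function near $T$,
$$w(t)\equiv2\Tr\{U(t)\chi\}-\Tr\{U(t-\delta)\chi U(\delta)\chi\}.$$
Let $\chi_1$ be $1$ or $\chi$. We shall show that $\Tr\{U(t-\delta)\chi_1U(\delta)\chi\}$ satisfies (\ref{amp}) with $T\cA$ replaced by
\begin{equation}\label{local}\sum_z\cA_z\int_0^T\chi(z(\tau))\,\chi_1(z(\tau+\delta))\,d\tau.\end{equation}
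This suffices, because $\{1-\chi(z(\tau))\}\{1-\chi(z(\tau+\delta))\}=0$.

Split the right hand factor $\chi$ into cutoffs with small microsupport. By (2), only the pieces near the closed rays matter. Again by
(2), we may insert cutoffs which are microlocally $1$ near the ray shortly before and shortly after each meeting with $\partial M$. We place
them in the collar where $\chi=0$. If several closed rays part at a jump, the trace splits into one term for each of them. Between consecutive
cutoffs, the evolution is the usual Fourier integral operator of geometric optics \cite{Ta,GM}, except across a jump.

Let $Q'$ and $Q''$ be the cutoffs before and after a jump from $b$ to $a$, let $\tau$ be the short time between them, and let $u=\cU Q'f$. The two
scalar equations give $v_-|_{r=0}$ in terms of $Q'f$, and give $Q''u(\tau)$ in terms of $v_+|_{r=0}$. Modulo smooth terms, only $v_-$ near $s=b$ and
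$v_+$ near $s=a$ enter. Since $a\ne b$, Lemma \ref{L4} (2) shows that these are related by the kernel
$$\frac1{2\pi}\int_0^\infty e^{-i\lambda(t-t')}\{\cH(s,s')+S^{-1}\}\,d\lambda.$$
By (\ref{dirac}), the departing and the arriving solutions with a boundary value $e^{-i\lambda t}\varphi(s)$, where $\varphi$ is smooth, are
$$e^{i\lambda(r-t)}(\varphi e_1+S^{-1})\qquad\text{and}\qquad e^{-i\lambda(r+t)}(\varphi e_2+S^{-1}).$$
We use the first in the variables $(t,s)$ and, through Green's formula, the second in the variables $(t',s')$. It follows that
$Q''U(\tau)Q'=Q''\cT Q'$ modulo a smoothing operator, where
\begin{equation}\label{jump}
\cT(r,s;r',s')=\frac1{2\pi}\int_0^\infty e^{i\lambda(r+r'-\tau)}\{\cH(s,s')\,e_1e_2^*+S^{-1}\}\,d\lambda.
\end{equation}

After a cyclic permutation, each term of our trace has the form $\Tr\{\cV_k\cT_k\cdots\cV_1\cT_1\}$. Here $\cT_j$ is the jump from $b_{j-1}$ to
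$a_j$, and $\cV_j$ is the evolution along $c_j$ with all its cutoffs. Let $\tau_j$ be the time spent in $\cV_j\cT_j$. Then $\sum\tau_j=t$, and we number the
factors so that only $\tau_1$ depends on $t$. Let $x_j=(r_j,s_j)$ be a point near $b_j$, with $x_0:=x_k$. We apply geometric optics along $c_j$ under
the integral in (\ref{jump}). The kernel of $\cV_j\cT_j$ becomes
$$\frac1{2\pi}\int_0^\infty e^{i\nu_j(d_{c_j}(x_j)+r_{j-1}-\tau_j)}\,m_j\,d\nu_j,$$
where $m_j$ is a symbol of order $0$ in $\nu_j$ with small support in $(x_j,x_{j-1})$. By (3), its leading term at $s_j=b_j$, $s_{j-1}=b_{j-1}$ is
$$\varepsilon(c_j)(\gamma/J_{c_j})^{1/2}\,\cH(a_j,b_{j-1})\,e_2e_2^*$$
times the symbols of the cutoffs along the ray.

Take the trace, integrate against $\rho(t)e^{i\lambda t}$, and put $\nu_j=\lambda\mu_j$. We obtain $(\lambda/2\pi)^k$ times an oscillatory integral with large
parameter $\lambda$ and phase
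$$t+\textstyle\sum_j\mu_j\{d_{c_j}(x_j)+r_{j-1}-\tau_j\}.$$
Integration by parts in $t$ and the $r_j$ confines all the $\mu_j$ to a neighborhood of $1$. Hold $r_0$ fixed. The phase then has a single critical point,
where $s_j=b_j$, $\mu_j=1$, $t=T$, and $r_j=r_{j-1}+\ell_{c_j}-\tau_j$. The critical value is $T$.

The Hessian is block diagonal. One block pairs $(\mu_1,\dots,\mu_k)$ with $(t,r_1,\dots,r_{k-1})$. It has determinant $\pm1$ and signature $0$, so it cancels
the factor $(\lambda/2\pi)^k$. Each variable $s_j$ contributes $e^{i\pi/4}\{2\pi/(\lambda\,\partial_s^2d_{c_j})\}^{1/2}$. By (3), the factors $\gamma/J_{c_j}$ cancel.
The leading term is therefore $\rho(T)e^{i\lambda T}\lambda^{-k/2}\cA_z$ times the symbols of the cutoffs, and the error is $O(\lambda^{-k/2-1})$. Varying $r_0$
translates the ray in time. We integrate over $r_0$ and add the pieces of $\chi$ to obtain (\ref{local}). \qed
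\medbreak

We turn to the inverse problem. Subscripts $1$ and $2$ will refer to the two surfaces.

\begin{lemma}\label{L6} Let $M_1$ and $M_2$ be generic, and let $w_1-w_2$ be smooth on $(0,\infty)$.\begin{enumerate}
\item There is a bijection between the chords of $M_1$ and of $M_2$ which preserves $\ell_c$ and $\Delta(c,c')$.
\item There is a homeomorphism $\phi:\partial M_1\rightarrow\partial M_2$ which takes the feet of each chord to the feet of the corresponding chord.
\item Fix walls $W_i\subset\tilde X_i$ and a lift $\tilde\phi:W_1\rightarrow W_2$ of $\phi$. In the global Fermi coordinates about these walls, put
$\Phi(r,s):=(r,\tilde\phi(s))$. Then $\Phi:\tilde X_1\rightarrow\tilde X_2$ is a quasi-isometry.
\item The boundary homeomorphism $h:\partial\tilde X_1\rightarrow\partial\tilde X_2$ of $\Phi$ satisfies $hG_1h^{-1}=G_2$. The resulting isomorphism
$G_1^+\rightarrow G_2^+$ preserves translation lengths.
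\end{enumerate}\end{lemma}

\head{Remark.} Theorem \ref{T1} (2) follows from this Lemma. Equal heat traces give $w_1=w_2$. We apply the theorem of Otal \cite{Ot} and Croke
\cite{Cr}: {\it for closed oriented surfaces of negative curvature, an isomorphism of fundamental groups which preserves translation lengths is induced
by an isometry of the universal covers.} Our doubles are only of class $C^2$. Otal's proof applies to such metrics; Butt \cite[Section 4]{Bu} has carried it
out even for their $C^{1,\alpha}$ limits.

The isometry obtained from (4) agrees with $h$ on the attracting fixed points, and hence on all of $\partial\tilde X_1$. Thus it conjugates $G_1$ to $G_2$ and descends to
a distance preserving homeomorphism $M_1\rightarrow M_2$. Such a map is a smooth isometry.

Use it to identify the two surfaces; a change of orientation only interchanges $S^+$ and $S^-$. The spin structures now differ by a class in
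$H^1(M;{\mathbb Z}_2)=H^1(M,\partial M;{\mathbb Z}_2)$. By (\ref{one}), the two values of $\cA(c)$ have opposite signs if this class is non-zero on $c$. So the class
vanishes on every chord. Every essential arc is homotopic to a chord without reflections, and such arcs generate $H_1(M,\partial M)$. Hence the spin
structures agree.

\head{Proof of (1).} Let $\cS$ be the singular support of $w$ in $(0,\infty)$. Let $\cS_0$ consist of the elements of $\cS$ which are not rational combinations of
smaller elements of $\cS$. By Theorem \ref{T2} and genericity, every $\ell_c$ lies in $\cS_0$, and every other element of $\cS_0$ is a multiple of the length of a closed
prime. Let $T$ and $T'$ be distinct elements of $\cS_0$. If both are lengths of chords, then $T+T'\in\cS$ by Theorem \ref{T2} (3). Otherwise $T+T'\notin\cS$ by
Theorem \ref{T2} (1) and genericity. Thus $\cS$ determines the set of lengths of chords. Distinct chords have distinct lengths, and this gives the bijection.
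It preserves the amplitudes, and hence it preserves $\Delta$. \qed

\head{Proof of (2).} We use a Gram matrix argument of the kind familiar from Wigner's theorem. Give ${\mathbb R}^3$ the form
$\langle x,y\rangle=x_1y_1+x_2y_2-x_3y_3$, and put
$$v(a,b):=\Big(\cos\frac{\pi(a+b)}L,\ \sin\frac{\pi(a+b)}L,\ \cos\frac{\pi(a-b)}L\Big).$$
Then
$$\langle v(a,b),v(a',b')\rangle=-[a,a'][b,b']-[a,b'][b,a'].$$
So the vectors $v_c:=v(a,b)/[a,b]$ satisfy $\langle v_c,v_c\rangle=1$ and $\langle v_c,v_{c'}\rangle^2=\Delta(c,c')$. The map $x\mapsto v(x,x)$ identifies $\partial M$ with the
circle of null lines, and $\langle v(x,x),v_c\rangle=0$ exactly when $x$ is a foot of $c$.

The induced form on ${\rm Sym}^2{\mathbb R}^3$ is non-degenerate. The closed set $\Omega:=\{v\otimes v:\langle v,v\rangle=1\}$ spans this space. By Lemma \ref{L3} (2), the tensors
$v_c\otimes v_c$ of either surface are dense in $\Omega$. By (1), the two families have the same Gram matrix. Hence a linear isometry carries one family to the other. It
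preserves $\Omega$, and so it preserves the set of asymptotic directions of $\Omega$. These directions are the squares of the null lines. We obtain a homeomorphism $\phi$ of the
circles. Since orthogonality is preserved, $\phi$ takes feet to feet. \qed
\medbreak

Call any map $\Psi=g_2\Phi g_1^{-1}$, with $g_i\in G_i$, a {\it chart} at the wall $g_1W_1$. A normal trajectory which starts at a foot of $c$ runs through
$c\,\bar c\,c\cdots$. One which starts at any other point never meets $\partial M$ orthogonally again. Thus (1) and (2) give the following property.
\begin{itemize}\item[$(*)$] A chart $\Psi$ at $V$ maps each geodesic normal to $V$ isometrically onto a geodesic normal to $\Psi(V)$. The first meets a wall
orthogonally at $x$ if and only if the second does so at $\Psi(x)$. In that case $\pr\Psi(x)=\phi(\pr x)$.
\end{itemize}

\head{Proof of (3).} For a wall $V\ne W_i$, let $n(V)$ be the point of $V$ nearest to $W_i$. Let $N_i\subset\tilde X_i$ be the set of all these points. By $(*)$,
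$\Phi(N_1)=N_2$.

There is an $R$ so that every open ball of radius $R$ meets $N_i$. Otherwise there are points $x_n$ with $\dist(x_n,N_i)\rightarrow\infty$. Choose $g_n\in G_i$ so that the
points $g_nx_n$ stay bounded. Along a subsequence, the walls $g_nW_i$ are constant or converge to a point $\zeta$ at infinity. Fix a wall $V$ which differs from the
constant wall, or which does not end at $\zeta$. The point of $V$ nearest to $g_nW_i$ stays bounded and belongs to $g_nN_i$. This is a contradiction.

Let $K\ge-\beta^2$ on both surfaces. In Fermi coordinates the metrics have the form $dr^2+\gamma^2ds^2$ with $|\partial_r\log\gamma|\le\beta$. So a curve of length $l$ which
starts at level $r$ projects to an arc of length at most $le^{\beta l}$ in that level. As $\Phi$ is isometric on the lines $s={\rm const}$, it suffices to bound the length of the image of an arc
$\{r\}\times I$ of length at most $1$.

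The box $[r-R,r+R]\times I$ has diameter at most $2R+1$. It therefore meets at most $n_0$ walls, where $n_0$ is a constant, and contains at most $n_0$ points of $N_1$. So its
image contains at most $n_0$ points of $N_2$. If the image arc were longer than $2(n_0+1)Re^{\beta R}$, then the image box would contain $n_0+1$ disjoint open balls of radius
$R$. This is impossible. Hence $\dist(\Phi x,\Phi y)\le C\dist(x,y)+C$. The same argument applies to $\Phi^{-1}$. \qed

\head{Proof of (4).} The map $h$ takes the end of each ray normal to $W_1$ to the end of its image under $\Phi$. It conjugates the stabilizer of $W_1$ to that of $W_2$.

For $g\in G_i$, let $O(g)$ be the set of $\zeta\in\partial\tilde X_i$ such that neither $\zeta$ nor $g\zeta$ is an end of $W_i$. For $\zeta\in O(g)$, let $x$ and $y$ be the feet of $\zeta$ on
$W_i$ and on $g^{-1}W_i$, and let $b_\zeta$ be a Busemann function at $\zeta$. For any walls $V_n\rightarrow\zeta$ we have
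\begin{equation}\label{sigma}
\sigma_i(g,\zeta):=b_\zeta(y)-b_\zeta(x)=\lim_{n\rightarrow\infty}\{\dist(g^{-1}W_i,V_n)-\dist(W_i,V_n)\}.
\end{equation}
This is continuous in $\zeta$. If $g\in G_i^+$ fixes $\zeta$, then $y=g^{-1}x$, and $|\sigma_i(g,\zeta)|$ is the translation length of $g$. Now fix $g\in G_1$.

\smallbreak\noindent{\it Step 1. For each $\zeta\in O(g)$ there is a $g'\in G_2$ with}
\begin{equation}\label{match}h(g\zeta)=g'h(\zeta)\qquad\text{and}\qquad\sigma_2(g',h\zeta)=\sigma_1(g,\zeta).\end{equation}
{\it Finitely many $g'$ suffice when $\zeta$ ranges over a compact subset of $O(g)$.}

By the proof of (3), there are walls $V_n$ with $n(V_n)\rightarrow\zeta$. Let $V_n'$ be the wall through $\Phi(n(V_n))$. Then $V_n\rightarrow\zeta$ and $V_n'\rightarrow h\zeta$. By $(*)$ we have
$\pr\Phi(n(V_n))=\phi(\pr n(V_n))$. Hence there is a chart $\Psi_n$ at $V_n$ which agrees with $\Phi$ at $n(V_n)$. After composing with the reflection in $V_n'$ if necessary, $\Psi_n$
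agrees with $\Phi$ on the whole common perpendicular of $W_1$ and $V_n$.

Let $x_n\in W_1$ and $y_n\in g^{-1}W_1$ be the points nearest to $V_n$. They converge to the feet $x$ and $y$ of $\zeta$. We have $\Psi_n(x_n)=\Phi(x_n)$, and all charts have the same
quasi-isometry constants. So the points $y_n':=\Psi_n(y_n)$ stay bounded, with a bound for large $n$ which is locally uniform in $\zeta$. By $(*)$, $y_n'$ is the point nearest to
$V_n'$ on some wall $W'$, and
$$\dist(W',V_n')=\dist(g^{-1}W_1,V_n),\qquad\pr y_n'=\phi(\pr y_n).$$
Pass to a subsequence so that $W'$ is fixed and $y_n'\rightarrow y'$. Then $y'$ is the foot of $h\zeta$ on $W'$, and $\pr y'=\phi(\pr y)$.

On the other hand, the foot of $h(g\zeta)$ on $W_2$ is $\Phi(gy)$, and this point also lies over $\phi(\pr y)$. Hence some $g'\in G_2$ takes $y'$ to $\Phi(gy)$. After composing with the
reflection in $W_2$ if necessary, $g'$ takes $h\zeta$ to $h(g\zeta)$. Since $W'=g'^{-1}W_2$, the second equation of (\ref{match}) follows from (\ref{sigma}). The finiteness holds because $y'$ and
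$\Phi(gy)$ range over bounded sets.

\smallbreak\noindent{\it Step 2. A single $g'$ satisfies (\ref{match}) on each component of $O(g)$.}

A compact arc of $O(g)$ is covered by finitely many closed sets, on each of which (\ref{match}) holds with one $g'$. If $g'$ and $hgh^{-1}$ have opposite orientations, they agree at
only two points. We may discard such $g'$, since the remaining closed sets still cover the arc.

Suppose that two remaining elements $g'$ and $g''$ satisfy (\ref{match}) at the same $\zeta$. Then $g'^{-1}g''$ lies in $G_2^+$ and fixes $h\zeta$. It takes the foot of $h\zeta$ on
$g''^{-1}W_2$ to the foot on $g'^{-1}W_2$. By (\ref{sigma}) and (\ref{match}), these feet lie on the same horocycle. So $g'^{-1}g''$ has translation length $0$, and $g'=g''$. The closed sets are
therefore disjoint. As the arc is connected, only one of them is non-empty.

\smallbreak\noindent{\it Step 3. The same $g'$ works on all components.}

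We may suppose that $gW_1\ne W_1$. Let $\zeta$ be an end of $W_1$, and let $g_+$ and $g_-$ be the elements found on the two sides of $\zeta$. Let $\iota_i$ be the reflection in $W_i$, and put
$\iota:=g\iota_1g^{-1}$. The point $g\zeta$ is fixed by $\iota$ and is not an end of $W_1$, so it lies in $O(\iota)$. By Step 2, $h\iota h^{-1}$ agrees near $h(g\zeta)$ with some $\iota'\in G_2$.

The square of $\iota'$ fixes an arc. Hence $\iota'$ is the reflection in a wall which ends at $h(g\zeta)$. The same is true of $g_+\iota_2g_+^{-1}$. Distinct walls have no common end, so
$\iota'=g_+\iota_2g_+^{-1}$. The identity $\iota g=g\iota_1$ gives $\iota'g_+=g_-\iota_2$. Therefore $g_+=g_-$. For the ends of $g^{-1}W_1$, we apply this argument to $g^{-1}$.

\smallbreak
We have shown that $hG_1h^{-1}\subset G_2$, and equality follows by symmetry. A non-trivial $g\in G_1^+$ is conjugate to an element whose axis is not $W_1$. The fixed points of that
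element lie in its set $O(g)$, and (\ref{match}) at one of them shows that the translation length is preserved. This completes the proof of Lemma \ref{L6}, and with it the proof of
Theorem \ref{T1}. \qed

\end{document}
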